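# Exponential decay of the persistent current in weakly interacting Anderson–Hubbard rings at any disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Persistent currents in one-dimensional rings with diagonal disorder and a Hubbard term $U$ are studied without truncating perturbation theory. We prove that, for every disorder strength and all sufficiently small $|U|$, the ground-state current is almost surely exponentially small in the ring length. The bound holds simultaneously for all fluxes and all electron numbers that a chemical potential can select. The decay length is at most the one-particle localization length times a logarithmic factor. No many-body gap or hypothesis on level statistics is assumed. Weak interactions therefore cannot restore the current of the clean metal in long rings.

**Keywords:** nanostructures; disordered systems; electronic transport; electron-electron interactions

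A ring threaded by a magnetic flux carries an equilibrium current [1], of order $1/L$ in a clean ring of length $L$. Early measurements gave currents well above the estimates for disordered, independent electrons [2]. Although later experiments agreed with those estimates [3], the discrepancy raised the question of whether interactions can undo the effect of disorder.

Chiappe, Vergés and Louis [4] addressed it in the Anderson–Hubbard model. Using second order perturbation theory for $L=100$, they found that repulsion brings the current close to its clean value when the disorder is moderate. Other studies also find an enhancement [5]. The renormalization group nevertheless predicts that long rings are insulating [6], in which case the flux dependence of the energy should be exponentially small [7].

Rigorous results cover other regimes. Bloch's theorem gives $O(1/L)$ in general, and faster decay if there is a gap [8]. Grover proved exponential flux insensitivity for the half-filled Mott insulator at large $U$, which has a charge gap [9]. Mastropietro proved ground-state localization in strong quasi-periodic potentials [10]. For random potentials, localization is known at zero density [11]. It is also known for strongly disordered spin chains, assuming limited level attraction or specially singular disorder [12]. None of these works treats electrons at positive density in a weak random potential.

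Here we treat that case. With unit hopping integral, the Hamiltonian is

$$
H(\Phi)=\sum_{x\sigma}\epsilon_x n_{x\sigma}-\sum_{x\sigma}\left[e^{2\pi i\Phi/L}c^\dagger_{x+1,\sigma}c_{x\sigma}+\mathrm{H.c.}\right]+U\sum_x n_{x\uparrow}n_{x\downarrow},\tag{1}
$$

where the $\epsilon_x$ are independent and uniform in $[-W/2,W/2]$. The current in a normalized eigenstate $\psi$ is

$$
I=-\frac1{2\pi}\langle\psi,\partial_\Phi H\,\psi\rangle .\tag{2}
$$

Let $E_N(\Phi)$ be the lowest energy with $N$ electrons. We call $N$ *stable* if it minimizes $E_N(\Phi)-\mu N$ for some $\Phi$ and some $\mu$. At $U=0$ every $N$ is stable. For $U\ne0$ some values may be skipped, but the rounding theorem for disordered systems [13] implies that the stable fillings $N/L$ become dense in $[0,2]$. Let $I_{\max}$ be the largest $|I|$ over all stable $N$, all $\Phi$ and all $N$-electron ground states.

The length scale is set by the problem at $U=0$. Let $u$ run over the normalized eigenvectors of the open one-particle chain with $b$ sites. For every $W>0$ there are constants $C_W,\xi\ge1$ such that [14]

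$$
\Gamma_b:=\mathbb E\sum_u|u(1)u(b)|\le C_W\,e^{-b/\xi}.\tag{3}
$$

**Theorem.** *There are absolute constants $c,C>0$ with the following property. Let $W>0$, and let the integer $b\geq1$ and the interaction $U$ satisfy*

$$
\Gamma_b\le cW^2/b^4,\qquad |U|\le cW/b^3 .\tag{4}
$$

*Then, for $L\ge L_0(W,b)$ and every integer $1\le K\le\sqrt L$,*

$$
\mathbb P\left(I_{\max}>e^{-cL/(Kb)}\right)\le L^9\,(CKb/L)^K .\tag{5}
$$

By (3), the first condition in (4) holds for some $b=O\big(\xi\ln(2+C_W\xi/W)\big)$, whatever $W$ is. Taking $K=11$ and using the Borel–Cantelli lemma gives, almost surely,

$$
\limsup_{L\to\infty}L^{-1}\ln I_{\max}\le-\frac{c}{11\,b}.
$$

The proof writes the current as a sum over space-time curves and bounds their weights by operator norms, as was done for gapped systems in [9,15]. The obstacle here is a positive density of regions with arbitrarily small charging energies. We enclose them between nonresonant barriers. Rare barriers were used in [16], and the picture of islands joined by weak links appears in [17]. To obtain a true exponential, we adapt the length of each barrier to its neighbouring islands and follow the median charge transferred through it.

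Besides (3), we use one published result, due to Yarotsky, in the form given by Henheik, Teufel and Wessel [18, Theorem 3 and the remark after it].

**(Y)** *There are absolute constants $c_0,C_0,\kappa>0$ with the following property. Consider an open spin chain of $\ell$ sites, of arbitrary dimensions. Suppose its on-site terms have unique ground states and gaps at least $g'$, and its nearest-neighbour terms have norms at most $c_0g'$. Then its ground state is unique. If its end sites are coupled arbitrarily to another system, then in every ground state of the whole, the expectation of an observable $O$ on the two central sites is within $C_0\|O\|e^{-\kappa\ell}$ of its value in the isolated chain.*

We fix absolute constants in this order: $A=\max(10,9/\kappa)$, a large integer $r\ge\max(40,C_0)$, a small $\zeta>0$, and a small $p\le1/4$ with $(1-2p)^{3A}\ge e^{-1/2}$. Put

$$
g=\frac{pW}{36b^2},\qquad \tau_0=\frac8g\ln\frac1\zeta,\qquad \delta=\frac{\zeta^2}{\tau_0}.
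$$

We take $\zeta$ so small that $\tau_0\ge1/g$ and $\delta/g\le\min(c_0/2,\,1/112)$. Throughout, $L$ is large. Until the last step $\mu$ is fixed and $-\mu N$ is included in the Hamiltonian.

We first rewrite (1) as a ring of blocks. Divide the sites into single sites $s_e$ alternating with windows $\Lambda_e$, in the order $s_1,\Lambda_1,\dots,s_{\bar n},\Lambda_{\bar n}$. Each window has $b$ sites, except the last, which has at most $2b$.

Diagonalize the one-particle Hamiltonian of each isolated window. Let $X_e$ be spanned by the eigenvectors with $|u(\text{first})|\ge|u(\text{last})|$, and $Y_e$ by the others. *Block* $j$ is the one-particle space $Y_{j-1}\oplus\mathbb C s_j\oplus X_j$. Let $N_j$ be its particle number and $H_j$ the quadratic part of the Hamiltonian compressed to it.

The remaining terms form *links* $V_e$ between blocks $e$ and $e+1$. The link $V_e$ contains the interaction on $s_e\cup\Lambda_e$, the hopping between $s_e$ and $Y_e$, and the hopping between $X_e$ and $s_{e+1}$. It transfers at most two electrons. The squares of the two hopping amplitudes add up to $\sum_u\min\big(u(\text{first})^2,u(\text{last})^2\big)$. Hence, for $e<\bar n$,

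$$
\|V_e\|\le(b+1)|U|+\Big(8\sum_u|u(\text{first})\,u(\text{last})|\Big)^{1/2}.\tag{6}
$$

A gauge transformation puts the flux on the link $\bar n$. After a Jordan–Wigner transformation, the $N$-electron Hamiltonian is the restriction of the spin Hamiltonian

$$
H_\theta=\sum_jH_j+\sum_{e<\bar n}V_e+\sum_{s=-2}^2e^{is\theta}V_{\bar n}^{(s)},\qquad\theta=2\pi\Phi+\pi N .
$$

Here $V_{\bar n}^{(s)}$ acts on blocks $1$ and $\bar n$ and moves $s$ electrons from the former to the latter. Let $\mathcal E=\min_\theta\inf\operatorname{spec}H_\theta$. For an interval $D$ of $|D|$ blocks, let $H_D$ be the sum of its block terms and interior links. Write $E_D$ for its lowest energy and $N_D$ for its particle number. The intervals used below avoid blocks $1$ and $\bar n$.

Resonances are controlled by a Wegner-type argument [19]. Suppose an event depends on $\nu$ potentials and that, under a common shift of them all, it occurs on a set of shifts of length at most $w$. Then its probability is at most $\nu w/W$. To see this, parametrize the cube of potentials by the shift and by the point at which the shift exits through one of the $\nu$ upper faces. A common shift of whole windows leaves the blocks and links unchanged.

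Call a block *good* if its one-particle levels are at distance at least $g$ from $\mu$ and both adjacent links have norm at most $\delta$. The first condition fails with probability at most $18gb^2/W=p/2$. By (4), (6) and Markov's inequality, so does the second if $c$ is small. For a good block, $H_j$ has gap at least $g$ above a unique ground state, whose particle number we call $N_j^*$.

Goodness of block $j$ is independent of the blocks up to $j-2$. By induction, the probability that a block is bad, given that a run of blocks just before it is good, is at most $p/(1-2p)\le2p$. Thus

$$
\mathbb P(\ell\text{ given consecutive blocks are good})\ge(1-2p)^\ell .\tag{7}
$$

Put $g_D=g|D|^{-8}$. Call $D$ *nonresonant* if all ground states of $H_D-vN_D$, for all $|v|\le g_D$, have the same particle number $N_D^*$. In that case

$$
H_D-E_D\ge g_D|N_D-N_D^*|.\tag{8}
$$

The ground-state particle number is monotone in $v$ and has at most $6b|D|$ jumps. Also, $H_D$ depends on at most $3b|D|$ potentials. So $D$ is resonant with probability at most $36g_Db^2|D|^2/W\le|D|^{-6}$.

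A *barrier* is an interval of an even number $\ell$ of good blocks, together with the $\ell+1$ links that touch them.

**Lemma 1.** *For large $n$, with probability at least $1-C/n$, a given arc of $n$ blocks contains successive barriers $B_1,\dots,B_m$ of lengths $\ell_k$, with $m\ge cn$ and at least one block between neighbours, such that the following holds. Each interval $J_k$ between the middle links of $B_k$ and $B_{k+1}$ is nonresonant, and*

$$
r\le|J_k|\le6\sqrt n,\qquad \ell_k,\ \ell_{k+1}\ge A\ln|J_k| .\tag{9}
$$

*Proof.* Let $\ell(s)=2\lceil A\ln s\rceil$. For $s\ge r$ this is at most $\min(3A\ln s,\,s/2)$. Call an interval of length $s\ge r$ in the arc a *defect* if it is resonant or contains no run of $\ell(s)$ good blocks.

Such an interval contains $\lfloor s/(\ell(s)+1)\rfloor$ independent candidate runs. By (7), each succeeds with probability at least $s^{-1/2}$. For large $r$, the interval is therefore a defect with probability at most $2s^{-6}$.

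Place the links at the integers $0,\dots,n$ and define

$$
\rho(x)=\max\Big\{r,\ \max_{D\text{ defect}}\big(2|D|-\tfrac1{10}\operatorname{dist}(x,D)\big)\Big\}.
$$

This function is $1/10$-Lipschitz. The number of points with $\rho>r$ is at most $Z=42\sum_{D\text{ defect}}|D|$, and $\mathbb EZ\le n/4$ for large $r$.

Intervals separated by a block are independent. The standard deviation of $Z$ is thus at most

$$
\sum_{s\geq r}42s\,[2n(2s+1)s^{-6}]^{1/2}\le C\sqrt n .
$$

So, with probability at least $1-C/n$, we have $Z\le n/2$ and no defect is longer than $\sqrt n$. Then $\rho\le2\sqrt n$.

Start at $x_0=0$. Given $x_k$, put $s=\lceil\rho(x_k)\rceil$, and stop if $x_k+2s>n$. Neither $[x_k+s,x_k+2s]$ nor any $[x_k,x]$ with $x\ge x_k+s$ is a defect, since that would force $\rho(x_k)\ge1.9s$. Choose for $B_{k+1}$ a run of $\ell(s)$ good blocks in the first interval, and let $x_{k+1}$ be its middle link. Then $J_k=[x_k,x_{k+1}]$ is nonresonant and $s\le|J_k|\le2s$.

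The next value of $s$ lies in $[0.7s,1.5s]$. This gives the separation of the barriers, and it gives (9) because $\ell(s)\ge A\ln3s$.

Finally, the intervals $J_k$ cover at least $n/3$ points with $\rho=r$. An interval containing such a point has $s\le2r$, so it contains at most $4r+1$ points. Hence $m\ge n/(15r)$. ∎

From now on we fix such an arc and assume nothing about the disorder elsewhere. *Island* $k$ consists of the blocks between $B_k$ and $B_{k+1}$, and $g_k=g_{J_k}$. Assign integers $N_j^*$ to the blocks outside the barriers in any way such that $\sum_{j\in J_k}N_j^*=N^*_{J_k}$. Write $q_j=N_j-N_j^*$ and $Q(D)=\sum_{j\in D}q_j$.

To record the transported charge, adjoin a counter $h_0\in\mathbb Z$ that $V^{(s)}_{\bar n}$ raises by $s$. The resulting Hamiltonian $\tilde H$ is, by Fourier transformation, the direct integral of the $H_\theta$. The *height*

$$
h_e=h_0+\sum_{j\le e}q_j
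$$

is changed only by the link $e$. Let $M_k$ be the median of the $\ell_k+1$ heights in $B_k$.

**Lemma 2.** *Let $S$ be a set of islands and $F$ a set of barrier blocks. On the subspace where $M_k\ne M_{k+1}$ for $k\in S$ and $q_j\ne0$ for $j\in F$, the quadratic form of $\tilde H-\mathcal E$ is at least*

$$
\frac1{16}\sum_{k\in S}g_k+\frac g8|F| .
$$

*Proof.* Differences of heights do not involve the counter, so it suffices to treat each $H_\theta$.

Let $D$ be an interval within a barrier, and multiply its links by $\lambda\in[0,1]$. By (Y), $H_D-vN_D$ has a unique ground state for all $|v|\le g/2$. By continuity from $\lambda=0$, that state has $Q(D)=0$. Hence $H_D-E_D\ge(g/2)|Q(D)|$.

Let $G$ be $H_\theta$ or one of the $H_{J_k}$, and take disjoint intervals $D$ of this kind in it. Removing the links that bound them changes both $G$ and its lowest energy by at most $2\delta$ per interval. Therefore

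$$
G-\inf\operatorname{spec}G\ge\sum_D\Big(\frac g2|Q(D)|-4\delta\Big).\tag{10}
$$

Let $Q_k$ be the sum of the $q_j$ over island $k$. Apply (10) to the two half-barriers in $J_k$, multiply by $2g_k/g\le1$, and add (8). This gives

$$
2(H_{J_k}-E_{J_k})\ge g_k\big(|Q_k|-16\delta/g\big).\tag{11}
$$

We transfer this to the ring. Put $R=\frac12\sum_{k\in S}g_k|Q_k|$. Multiply the middle links that bound the $J_k$, $k\in S$, by $\lambda$, and call the result $H_\theta^\lambda$. Set

$$
f(\lambda)=\inf\operatorname{spec}(H^\lambda_\theta-R)-\inf\operatorname{spec}H^\lambda_\theta .
$$

At $\lambda=0$ these intervals decouple, so (11) gives $f(0)\ge-8(\delta/g)\sum_Sg_k$.

For almost every $\lambda$, $f'$ is the difference of two ground-state expectations of the sum of those middle links. Since $R$ acts outside the barriers, (Y) applies to both. By (9), each link bounding $J_k$ contributes at most $2C_0\delta e^{-\kappa\ell}\le2\delta g_k/g$. Thus $f(1)\ge-12(\delta/g)\sum_Sg_k$, and so

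$$
2(H_\theta-\mathcal E)\ge\sum_{k\in S}g_k\big(|Q_k|-24\delta/g\big).\tag{12}
$$

Next let $e_k$ be the last link of $B_k$. At least half of the links $e$ of $B_k$ satisfy $|h_e-h_{e_k}|\ge|M_k-h_{e_k}|$. For each $k\in S$, with probability $4g_k/g\le1$, choose such a barrier link $e$ uniformly among all $\ell_k+1$ and take the interval between $e$ and $e_k$. Averaging (10) over these choices gives

$$
H_\theta-\mathcal E\ge\sum_{k\in S}g_k\big(|h_{e_k}-M_k|-16\delta/g\big).\tag{13}
$$

The same holds with $M_{k+1}$ and the first link $e_k'$ of $B_{k+1}$. Since $Q_k=h_{e'_k}-h_{e_k}$, adding the three inequalities yields

$$
4(H_\theta-\mathcal E)\ge\sum_{k\in S}g_k\big(|M_{k+1}-M_k|-56\delta/g\big).
$$

On the stated subspace, $H_\theta-\mathcal E$ is therefore at least $\sum_Sg_k/8$. By (10) for single blocks, it is also at least $g|F|/4$. Average these two bounds. ∎

We now turn to the current of a single ring. Let $\psi$ be a normalized eigenvector of $H_\theta$ with eigenvalue

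$$
E\le\mathcal E+L^{-6}.\tag{14}
$$

Then $\tilde\psi=\sum_a\psi\otimes|a\rangle$ is a generalized eigenvector of $\tilde H$.

Expand $e^{-\tau(\tilde H-E)}$, over a long time interval, in powers of all the links. Between the factors, insert projections onto the counter and the block charges. A *history* specifies when each link acts and the charges in between. With initial vector $\psi\otimes|a\rangle$ and final vector $\tilde\psi$, this absolutely convergent series defines a complex measure $\langle\cdot\rangle_a$ on histories, of total mass one. Put $\langle\cdot\rangle=\sum_a\langle\cdot\rangle_a$.

Since these measures are not positive, all decompositions of events below are exact identities. For $t<t'$,

$$
\big\langle e^{is[h_0(t')-h_0(t)]}\big\rangle_0=\big\langle\psi,e^{-(t'-t)(H_{\theta+s}-E)}\psi\big\rangle .
$$

Moreover, $M_1-h_0$ depends only on the block charges, so its expectation is independent of time. Differentiating at $s=0$ gives

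$$
\big|\langle M_1(t')-M_1(t)\rangle_0\big|=(t'-t)\,|I| .\tag{15}
$$

For each barrier $B_k$, divide time into *slabs* of length $\tau_0$, grouped into *periods* of $\ell_k$ slabs. Shift these grids so that the periods of neighbouring barriers have no common endpoint.

An *elementary event* is a finite conjunction of conditions of three types:

1. the heights lie in a given set at a given time, or throughout a given time interval;
2. a given barrier link does not act in a given slab;
3. a given barrier link acts in a given slab.

**Lemma 3.** *Let an elementary event $\Omega$ involve a time interval of length $T$. Suppose it has $a$ conditions of type 2 or 3, of which $a'$ are of type 3. Suppose also that, for some $k$ and $t<t'$, it requires $M_k\le0$ at one of the times $t,t'$ and $M_k\ge1$ at the other. Let its conditions of type 1 impose at time $\tau$ the constraints of Lemma 2, with sets $S(\tau)$ and $F(\tau)$. Then*

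$$
|\langle1_\Omega\rangle|\le2L^8\,e^{a\zeta^2}(2\zeta^2)^{a'}\exp\Big(2L^{-6}T-\int\Big[\sum_{i\in S(\tau)}\frac{g_i}{16}+\frac g8|F(\tau)|\Big]d\tau\Big).
$$

*Proof.* Resum the series. Conditions of type 1 insert projections or compress the generator to their range. A condition of type 2 deletes a link from the generator during the slab. A condition of type 3 deletes it until its first action, inserts it there, and integrates over that time. Outside the interval of length $T$, the vector $\tilde\psi$ is stationary.

Suppose $M_k(t)\le0<M_k(t')$, and put $\eta=L^{-8}$. Conjugate the evolution by $e^\omega$, where

$$
\omega=-\eta|M_k|\ \text{ before }t,\qquad \omega=\eta M_k\ \text{ on }[t,t'],\qquad \omega=\eta|M_k|\ \text{ after }t'.
$$

The required signs of $M_k$ make these weights agree at $t$ and $t'$. In the opposite case, use $-\eta M_k$ in the middle. Both boundary vectors become $e^{-\eta|M_k|}\tilde\psi$, whose squared norm is $\coth\eta\le2L^8$.

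Only the links of $B_k$ change $M_k$, each by at most two. The conjugation therefore changes the generator by at most $4\delta L(e^{2\eta}-1)\le L^{-6}$ in norm. Each deleted link changes it by at most $\delta$, and each inserted link has norm at most $2\delta$. Lemma 2 and (14) now bound the real part of the compressed generator from below, and hence bound the norm of each propagator. Multiplying these bounds and using $\delta\tau_0=\zeta^2$ proves the claim. ∎

Next we identify what must happen when a median changes. A *cell* is a block of a barrier during one slab. It is *quiet* if neither adjacent link acts and $q_j=0$ throughout the slab; otherwise it is *noisy*. Cells are adjacent if they share a side. A *cluster* is a connected component of noisy cells of that barrier.

**Lemma 4.** *If $M_k$ changes during a slab, the clusters meeting that slab contain at least $\ell_k/2$ cells.*

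*Proof.* Suppose they contain fewer. Then more than $\ell_k/2$ blocks have no cell in any of these clusters; call them free. A free block is quiet in the slab, so its two links have equal, constant heights there.

A cluster that meets the slab between two free blocks lies strictly between them. Consider the sum of the $q_j$ over the cells of this cluster at time $\tau$. It does not change when a link acts, since the two cells concerned belong to the same cluster. It does not change at the end of a slab, since a block with $q_j\ne0$ is noisy in both slabs. The cluster is finite, so the sum is always zero.

The total of the $q_j$ between any two free blocks thus vanishes throughout the slab. All links touching free blocks therefore have one constant height. They form a majority, so $M_k$ is constant. ∎

Define $\sigma_k(\tau)$ to be $1$ if $M_k\ge1$ at the start of the period containing $\tau$, and $0$ otherwise. Draw these values in $m$ adjacent columns over a time interval $[0,\beta]$ whose ends are not endpoints of periods.

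The boundary between the values $0$ and $1$ is a disjoint union of simple curves, each closed or ending on the boundary of the rectangle. A curve consists of vertical *segments* on the lines between columns and horizontal *steps* across a column at the end of a period. Line $k$ separates columns $k$ and $k+1$.

We regard the values on its two sides as part of a curve $\gamma$. The event $1_\gamma$ that $\gamma$ occurs prescribes $\sigma_k$ on the periods that border it, and nothing else.

**Lemma 5.** *If $\gamma$ has at least one step, then*

$$
|\langle1_\gamma\rangle|\le CL^8\prod_{\text{steps}}2e^{-\ell_k}\prod_{\text{segments}}e^{-g_ky/32},\tag{16}
$$

*where $k$ labels the column of a step or the line of a segment, and $y$ is the length of the segment.*

*Proof.* Call a period *active* if the indicator $1(M_k\ge1)$ is not constant on its closure. Decompose $1_\gamma$ according to which prescribed periods are active. A period ending in a step is necessarily active. An inactive period is a condition of type 1.

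In each column, select at least a third of the active periods, with indices at least three apart. For an unselected active period, write the condition as "prescribed initial value" minus "prescribed value throughout". This costs a factor two.

For a selected period, with $\ell=\ell_k$, decompose according to the first slab in which the indicator changes. There are $\ell$ choices, and each is a difference of two conditions of type 1. Then explore the cells one at a time in a fixed order. Begin with the cells of that slab, continue with neighbours of the noisy cells already found, and stop upon finding $\ell/2$ noisy cells.

By Lemma 4 the exploration succeeds. It reveals at most $3\ell$ cells, so it has at most $2^{3\ell}$ mutually exclusive outcomes. The revealed cells lie within $\ell/2$ slabs of the starting slab. Different selected periods therefore involve disjoint cells.

Split each noisy cell into three exclusive cases: its left link acts; only its right link acts; or neither acts and $q_j\ne0$ throughout. All resulting events are elementary, and any step of $\gamma$ supplies the sign change required in Lemma 3.

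In that lemma, an acting link gives $2\zeta^2$ and serves at most two cells. The third case gives $e^{-g\tau_0/8}=\zeta$. Each noisy cell thus contributes at most $2\zeta$. The at most $6\ell$ conditions on links cost $e^{6\ell\zeta^2}\le2^\ell$. In total, a selected period contributes at most

$$
2\ell\cdot2^{3\ell}\cdot3^{\ell/2}\cdot2^\ell(2\zeta)^{\ell/2}\le(6144\,\zeta)^{\ell/2}.
$$

Along a segment on line $k$, the conditions force $M_k\ne M_{k+1}$ except during adjacent active periods. The segment therefore contributes $e^{-g_ky/16}$, provided we charge each active period a factor at most

$$
\exp\big(\ell\tau_0\,gr^{-8}/8\big)\le\zeta^{-\ell/12}.
$$

Share the gain from the selected periods among all active periods of the column. Each then contributes at most

$$
2(6144\,\zeta)^{\ell/6}\,\zeta^{-\ell/12}\le e^{-\ell},
$$

if $\zeta$ is a sufficiently small absolute constant.

All conditions lie in a time interval of length at most $\sum y+4L\tau_0$. By (9), $g_k\ge6^{-8}gL^{-4}$. The factor $e^{2L^{-6}T}$ is therefore at most $e\prod e^{g_ky/64}$.

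It remains to sum over the optional active periods, which gives at most $\prod(1+e^{-\ell})$ over the prescribed periods. A segment on line $k$ borders at most $2(y/\tau_0+2)$ periods, each with $e^{-\ell}\le|J_k|^{-10}$. A step borders two. There is at most one more segment than there are steps. The product is thus at most $2^{\#\text{steps}}\prod e^{g_ky/64}$, and (16) follows. ∎

**Lemma 6.** *Under (14), $|I|\le CL^8e^{-m}/\tau_0$.*

*Proof.* For integers $M,M'$ we have

$$
\sum_a\big[1(M'+a\ge1)-1(M+a\ge1)\big]=M'-M .
$$

Let $t,t'$ be the starts of the periods of $B_1$ containing $0$ and $\beta$. Then

$$
\langle M_1(t')-M_1(t)\rangle_0=\langle\sigma_1(\beta)-\sigma_1(0)\rangle=\sum_\gamma w(\gamma)\langle1_\gamma\rangle,\tag{17}
$$

where $w(\gamma)$ is the signed number of steps of $\gamma$ in column $1$. The sums over $a$ converge absolutely for curves with a step. Indeed, a given history has that step for at most twice as many values of $a$ as it has link actions.

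The number $w(\gamma)$ is an intersection number with a vertical line. It vanishes for closed curves and for curves with both ends on the same vertical side. In all cases $|w(\gamma)|\le2^{\#\text{steps}}$, and we absorb this bound as an extra factor two per step.

Build a curve by *moves*, each a segment followed by a step. A move from line $k$ has two directions and two possible columns, and its possible step times are at least $\tau_0$ apart. By (9) and (16), the total weight of all such moves is at most

$$
4\Big(1+\frac{32}{g_k\tau_0}\Big)\cdot4|J_k|^{-10}\le528\,|J_k|^{-2}\le e^{-1}.
$$

A curve joining the two vertical sides has at most $\beta/\tau_0+1$ choices for its first step and needs at least $m-1$ moves. These curves contribute at most $CL^8(\beta/\tau_0+1)e^{-m}$ to (17).

A curve with an end on the top or bottom has at most $2m$ starting points. These curves contribute at most $CL^9$, independently of $\beta$.

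Insert these bounds in (15), divide by $t'-t=\beta+O(L\tau_0)$, and let $\beta\to\infty$. ∎

*Proof of the Theorem.* If $|\mu|>W/2+2+|U|$, the minimizing state is empty or full and carries no current. Cover the remaining range by a grid of spacing $L^{-8}$, with at most $L^9$ points.

Choose $K$ arcs of $n=\lfloor L/(4Kb)\rfloor$ blocks, separated by at least one block and avoiding blocks $1$ and $\bar n$. They depend on disjoint sets of potentials. By Lemma 1, outside an event of probability at most $L^9(C/n)^K$, every grid point has an arc with $m\ge cn$ barriers. This is the probability bound in (5).

At each grid point, Lemma 6 now shows that every eigenstate satisfying (14) has

$$
|I|\le X:=e^{-cL/(Kb)},
$$

after decreasing $c$. The polynomial prefactor is absorbed because $K\le\sqrt L$.

It remains to verify (14). Fix a grid point $\mu_0$, and put $e_N(\Phi)=E_N(\Phi)-\mu_0N$. This function is periodic and Lipschitz. Wherever $e_N\le\mathcal E+L^{-6}$, its derivative is at most $2\pi X$ in absolute value, almost everywhere. By continuity, if $e_N\le\mathcal E+\frac12L^{-6}$ at one flux, then it varies by at most $2\pi X$ and satisfies (14) at every flux.

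Apply this first to a particle number that attains $\mathcal E$. We obtain $\min_Ne_N(\Phi)\le\mathcal E+2\pi X$ for all $\Phi$.

Now let $N$ be stable at $(\Phi_0,\mu)$, with $|\mu-\mu_0|\le L^{-8}$. Then

$$
e_N(\Phi_0)\le\mathcal E+2\pi X+2L^{-7}\le\mathcal E+\tfrac12L^{-6}.
$$

Hence every $N$-electron ground state, at every flux, satisfies (14) and has $|I|\le X$. ∎

The theorem also bounds averages over many rings, which were considered in [4]. One always has $|I|\le2$. Taking $K=\lfloor\sqrt L\rfloor$ in (5) gives, for large $L$,

$$
\mathbb E\,I_{\max}\le e^{-c\sqrt L/b}+2e^{-\sqrt L}.
$$

This uses no cancellation between rings. It therefore also bounds the half-period harmonic that survives an average over ring lengths.

In conclusion, weakly interacting Anderson–Hubbard rings satisfy Kohn's criterion for an insulator [7] at every disorder strength, with exponential decay of the current. Since the proof compares (1) with no approximate solution, the bound holds to all orders in $U$ and beyond. In the range (4), a recovery of the clean current can only be a finite-size effect.

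The result has three limitations. The range of $U$ is small at weak disorder and does not reach the values near the hopping integral used in [4]. Electron numbers skipped by the chemical potential are not covered, and in a given sample these may include $N=L$. Finally, the decay rate is not sharp, so the theorem is compatible with an increase of the localization length by repulsion.
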